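\documentclass[11pt,twoside]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)}}

\DeclareMathOperator{\Ho}{H}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\id}{id}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\IQ}}
\newcommand{\Qpbar}{\overline{\IQ}_p}
\newcommand{\reg}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
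\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The Beauville--Bogomolov decomposition over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider smooth projective varieties over $\IQ$, of arbitrary dimension, which have trivial canonical bundle and good reduction at every prime. We prove that their Beauville--Bogomolov decomposition contains no abelian variety, no hyperk\"ahler manifold and no Calabi--Yau threefold. Consequently, their geometric fundamental group is finite. The reason is a general property of varieties with everywhere good reduction: a non-zero holomorphic form cannot be pulled back into the ideal generated by the forms of degree one, two and three. No conjecture on $L$-functions is assumed.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the question of which smooth projective varieties over $\IQ$ have good reduction at every prime. For curves, the question was raised by Shafarevich; for higher dimensions, see \cite[pp.\ 242--243]{Maz} and \cite[Sect.\ 1]{BMP}. We look at varieties $X$ with trivial canonical bundle. By the theorem of Beauville and Bogomolov \cite{Bea}, the complex manifold $X_\IC$ has a finite \'etale cover of the form
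\begin{equation}\label{BB}
 X'=A\times \prod_i Y_i\times \prod_j Z_j\,.
\end{equation}
Here, $A$ is an abelian variety, each $Y_i$ is hyperk\"ahler, and each $Z_j$ is a simply connected Calabi--Yau manifold of dimension at least $3$.

Fontaine \cite{Fon85,Fon93} and Abrashkin \cite{Abr} proved that a variety with everywhere good reduction satisfies
\begin{equation}\label{FA}
 h^{a,b}(X_\IC)=0\qquad\text{for $a\neq b$ and $a+b\le 3$.}
\end{equation}
Hence, $X_\IC$ itself is not a non-zero abelian variety, a hyperk\"ahler manifold, or a Calabi--Yau threefold. This leaves open whether such varieties can be factors of $X'$. There are two difficulties. First, the factors need not be visible in the cohomology of $X$ in degrees below $\dim X$; see Section \ref{example}. Second, they need not inherit the hypothesis. The cover can degenerate at the primes dividing the order of its Galois group, and its factors are only defined over some number field, over which abelian varieties with everywhere good reduction may well exist. We show that, nevertheless, these factors never occur.

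\begin{theorem}\label{main}
Let $X$ be a smooth projective variety over $\IQ$ with everywhere good reduction and trivial canonical bundle. Then the fundamental group of $X(\IC)$ is finite, and the universal cover is a product of Calabi--Yau manifolds of dimension at least $4$.
\end{theorem}

We deduce this from a statement which has no hypothesis on the canonical bundle. For a smooth projective complex variety $M$, let
\[
 \Omega(M):=\bigoplus_{q\ge 0}\Ho^0(M,\Omega^q_M)
\]
be its algebra of holomorphic forms, and let $\fa(M)\subset\Omega(M)$ be the ideal generated by the forms of degree $1$, $2$ and $3$.

\begin{theorem}\label{ideal}
Let $X$ be a smooth projective variety over $\IQ$ with everywhere good reduction, and let $f\colon M\dashrightarrow X_\IC$ be a dominant rational map from a smooth projective complex variety. Then
\[
 f^*\Omega(X_\IC)\cap\fa(M)=0\,.
\]
\end{theorem}

Nothing is assumed about the field of definition or the reduction of $M$. For $f=\id$, we recover the case $b=0$ of \eqref{FA}. Another special case is

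\begin{cor}\label{introcor}
Let $X$ be a smooth projective variety over $\IQ$ with everywhere good reduction. If $X_\IC$ is dominated by a product of varieties of dimension at most $3$, for instance by a product of curves, then $h^{q,0}(X_\IC)=0$ for all $q>0$.
\end{cor}

Let us point out what we do not prove. We do not decide whether a positive-dimensional variety as in Theorem \ref{main} exists. If the canonical bundle is only assumed to be torsion, our result is partial: the fundamental group is finite unless \eqref{BB} contains a Calabi--Yau factor of odd dimension at least $5$, and it is always finite for $\dim X\le 5$; see Section \ref{torsion}.

Apart from \eqref{FA}, the closest earlier result is Schr\"oer's theorem that there is no Enriques surface over $\IZ$ \cite{Schr}. It completes the case of surfaces with $c_1=0$, and it does not follow from our method. Stronger restrictions than \eqref{FA} are known under conjectures on $L$-functions; see \cite{Mes}, \cite{CL}, and, for hypersurfaces, \cite{Che}.

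Our arithmetic input is the theorem on $7$-adic Galois representations which underlies Fontaine's proof of \eqref{FA}. We apply it to representations which are extracted from the simple factors of a monodromy group by means of lifting theorems of Tate and Di Matteo. The idea that the Hodge weights on the simple factors of a monodromy or Mumford--Tate group obstruct domination by products is due to Deligne \cite[Sect.\ 7]{DelK3} and Schoen \cite{Scho}. An abelian factor with complex multiplication contributes no simple factor at all. To cover this case as well, we derive the final contradiction at the real place of $\IQ$.

Here is an outline. Section \ref{prelim} contains our conventions and the results that we quote on Galois representations. In Section \ref{galois}, we show that the tensor square of a representation with small Hodge--Tate weights has no irreducible constituent of level one other than characters. Theorem \ref{ideal} is proved in Section \ref{forms}. In Section \ref{structure}, we deduce Theorem \ref{main} and discuss torsion canonical bundles. Section \ref{further} treats domination by products, including Corollary \ref{introcor}, and varieties of Kodaira dimension zero.

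\section{Notations and preliminaries}\label{prelim}

\subsection{Notations and conventions}
\begin{enumerate}
\item Varieties are geometrically integral. A smooth projective variety over $\IQ$ has \emph{everywhere good reduction} if it has a smooth proper model over $\IZ_\ell$ for every prime $\ell$. This holds for the generic fibre of a smooth projective scheme over $\IZ$.
\item A \emph{hyperk\"ahler manifold} $Y$ is an irreducible holomorphic symplectic manifold; the algebra $\Omega(Y)$ is generated by the symplectic form. A \emph{Calabi--Yau manifold} $Z$ is a simply connected projective manifold of dimension at least $3$ such that $\Omega(Z)$ is spanned by $1$ and a nowhere vanishing form of top degree.
\item We let $\Qbar\subset\IC$ be the field of algebraic numbers and write $G_K=\Gal(\Qbar/K)$ for a number field $K\subset\Qbar$. Complex conjugation is denoted by $c\in G_\IQ$. For every prime $\ell$, we fix a decomposition group $D_\ell\subset G_\IQ$ with inertia subgroup $I_\ell$.
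\item Throughout, $p=7$, and $\cyc$ is the $p$-adic cyclotomic character.
\item A \emph{representation} of $G_K$ is a continuous representation on a finite-dimensional $\Qpbar$-vector space. It is always defined over a finite extension of $\IQ_p$. The notions of $p$-adic Hodge theory refer to the restriction to $G_K\cap D_p$. Hodge--Tate weights do not change if $K$ is enlarged.
\item The \emph{monodromy group} of a representation is the Zariski closure of its image. A \emph{constituent} is an irreducible subquotient.
\end{enumerate}

\subsection{Representations of level one}

\begin{definition}
A representation of $G_\IQ$ is \emph{of level one} if it is unramified at every prime $\ell\neq p$ and crystalline at $p$.
\end{definition}

This property passes to subquotients, direct sums, tensor products and duals. Hence, if $H$ is the monodromy group of a representation of level one, every algebraic representation of $H$ is of level one.

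\begin{theorem}[{\cite[Thm.\ 2]{Fon93}}]\label{Fontaine}
Let $V$ be a finite-dimensional $\IQ_7$-vector space with a continuous action of $G_\IQ$ which is unramified outside $7$ and crystalline at $7$ with Hodge--Tate weights in $[0,3]$. Then $V$ has a $G_\IQ$-stable filtration such that $G_\IQ$ acts on each graded piece by a power of $\cyc$.
\end{theorem}

\begin{cor}\label{small}
An irreducible representation of level one whose Hodge--Tate weights lie in an interval of length $3$ is a power of $\cyc$. In particular, this applies to every character of level one.
\end{cor}
\begin{proof}
After a Tate twist, the weights lie in $[0,3]$. Choose a model over a finite extension of $\IQ_7$ and regard it as a $\IQ_7$-vector space. By Theorem \ref{Fontaine}, it contains a non-zero vector on which $G_\IQ$ acts by a power of $\cyc$. By irreducibility, this vector spans the representation over $\Qpbar$.
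\end{proof}

\begin{lemma}\label{connected}
The monodromy group $H$ of a representation $N$ of level one is connected. For every number field $K$, the restriction $N|_{G_K}$ has the same monodromy group. In particular, it is irreducible if $N$ is.
\end{lemma}
\begin{proof}
A faithful representation of $H/H^0$ is of level one and has finite image. A crystalline representation with finite image is unramified. So $H/H^0$ is the Galois group of an extension of $\IQ$ which is unramified at all primes, and it is trivial by Minkowski's theorem. The monodromy group of $N|_{G_K}$ is a closed subgroup of finite index in $H$, hence equal to $H$.
\end{proof}

\subsection{Cohomology}\label{cohomology}
Let $F$ be a smooth projective variety over a number field $K\subset\IC$. We write $\Ho^k(F):=\Ho^k(F(\IC),\IQ)$. The comparison with \'etale cohomology turns $\Ho^k(F)\otimes\Qpbar$ into a representation of $G_K$. We will use the following standard facts.
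\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} The representation $\Ho^k(F)\otimes\Qpbar$ is Hodge--Tate, and its weights lie in an interval of length $k$; see \cite{Fal}.
\item\label{H2} If $X$ is a smooth projective variety over $\IQ$ with everywhere good reduction, then $\Ho^q(X)\otimes\Qpbar$ is of level one. This follows from smooth proper base change and the crystalline comparison theorem \cite{Fal,Tsu}. It is pure of weight $q$ by \cite{DelWeil}.
\item\label{H3} For $X$ over $\IQ$, complex conjugation of $X(\IC)$ induces an involution $F_\infty$ of $\Ho^q(X)$. Its $\Qpbar$-linear extension is the action of $c$, and its $\IC$-linear extension interchanges $\Ho^{a,b}(X)$ and $\Ho^{b,a}(X)$; see \cite[Sect.\ 0.2]{DelVal}.
\end{enumerate}

\section{Tensor squares of Galois representations}\label{galois}

\subsection{Lifting projective representations}
We need the following two results.
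\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} (Tate; see \cite[Sect.\ 2.1]{Pat}) Every continuous homomorphism $G_\IQ\to\PGL_m(\Qpbar)$ lifts to a continuous homomorphism $G_\IQ\to\GL_m(\Qpbar)$.
\item\label{L2} (Di Matteo \cite{DM}) If $R$ and $R'$ are non-zero representations of $D_p$ such that $R\otimes R'$ is crystalline, then there is a character $\eta$ of $D_p$ such that $R\otimes\eta^{-1}$ is crystalline.
\end{enumerate}
Over $\IQ$, one can control the ramification of a lift. For finite images, this argument goes back to Tate as well.

\begin{lemma}\label{lift}
Let $R$ be a non-zero finite-dimensional $\Qpbar$-vector space, and let $r\colon G_\IQ\to\PGL(R)$ be a continuous homomorphism such that the representation $\End(R)$ is of level one. Then $r$ lifts to a representation of level one on $R$.
\end{lemma}
\begin{proof}
By \ref{L1}, there is a continuous lift $\tilde r$. In a suitable basis, it takes values in $\GL_m(\reg_E)$ for a finite extension $E$ of $\IQ_p$.

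Let $\ell\neq p$. As $\PGL(R)$ acts faithfully on $\End(R)$, the group $I_\ell$ acts on $R$ by a scalar character $\varepsilon_\ell$. Since $D_\ell/I_\ell$ is procyclic, $\tilde r(D_\ell)$ is abelian. So $\varepsilon_\ell$ factors through the image of $I_\ell$ in $D_\ell^{\mathrm{ab}}$, which is $\IZ_\ell^\times$. In particular, $\varepsilon_\ell$ has finite order. The reduction of $\tilde r$ modulo $p$ has finite image, so it is unramified at almost all $\ell$. For these $\ell$, the values of $\varepsilon_\ell$ are roots of unity in $1+p\reg_E$, which forces $\varepsilon_\ell=1$.

At $p$, the representation $R\otimes R^\vee=\End(R)$ is crystalline. Let $\eta$ be as in \ref{L2} and set $\varepsilon_p:=\eta|_{I_p}$. This character factors through $\IZ_p^\times$.

By class field theory, $G_\IQ^{\mathrm{ab}}=\prod_\ell\IZ_\ell^\times$ is the direct product of the images of the inertia groups. Hence, there is a continuous character $\varepsilon$ of $G_\IQ$ with $\varepsilon|_{I_\ell}=\varepsilon_\ell$ for all $\ell$, including $\ell=p$. The lift $\tilde r\otimes\varepsilon^{-1}$ is unramified outside $p$. Its restriction to $D_p$ is an unramified twist of $R\otimes\eta^{-1}$, hence crystalline.
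\end{proof}

\subsection{Constituents of level one}
In the next statement, the field $K$ is arbitrary and $U$ may be ramified.

\begin{prop}\label{square}
Let $F$ be a smooth projective variety over a number field $K$, let $k\le 3$, and set $U=\Ho^k(F)\otimes\Qpbar$. Let $N$ be an irreducible representation of level one such that $N|_{G_K}$ is a subquotient of $U\otimes U$. Then $N$ is a power of $\cyc$.
\end{prop}
\begin{proof}
By Corollary \ref{small}, it suffices to show that $\dim N=1$. Suppose that $\dim N>1$.

Let $U_0$ be the semisimplification of $U$ and let $\Gamma$ be its monodromy group. This group is reductive, and after enlarging $K$ it is connected. By Lemma \ref{connected}, the restriction $N|_{G_K}$ is irreducible, so it is a constituent of $U_0\otimes U_0$. This makes $N$ an algebraic representation of $\Gamma$. Again by Lemma \ref{connected}, the image of $\Gamma$ in $\GL(N)$ is the monodromy group $H$ of the $G_\IQ$-representation $N$.

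As $N$ is irreducible of dimension greater than one, the connected reductive group $H$ is not a torus. Thus, it has a simple adjoint quotient $S$. Let $C$ be the kernel of the surjection $\Gamma\to H\to S$, and let $S'\subset\Gamma$ be the almost simple normal subgroup which maps onto $S$. Then $\Gamma=S'\cdot C$, and $C$ commutes with $S'$. Since $S'$ acts faithfully on $U_0$, there is an irreducible $S'$-submodule $R\subset U_0$ with $\dim R>1$. The centre of $S'$ acts on $R$ by scalars, so we get a homomorphism $S\to\PGL(R)$. Consider the composition
\[
 r\colon G_\IQ\to H\to S\to\PGL(R)\,.
\]
The representation $\End(R)$ is an algebraic representation of $H$, hence of level one. By Lemma \ref{lift}, we can lift $r$ to a representation of level one on $R$. This representation is irreducible, because the image of $G_\IQ$ is Zariski dense in $S$.

It remains to bound its Hodge--Tate weights. The $R$-isotypic component of $U_0$ is a $\Gamma$-stable direct summand. It is of the form $R\otimes\Hom_{S'}(R,U_0)$, where $S'$ acts on the first and $C$ on the second factor. Therefore,
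\[
 \End(R)\cong\End(R)\otimes\id\subset\End(U_0)
\]
is a $\Gamma$-submodule on which $\Gamma$ acts through $S$. So the constituents of $\End(R)|_{G_K}$ are constituents of $\End(U)$. By \ref{H1}, their Hodge--Tate weights lie in $[-3,3]$. The weights of $\End(R)$ are the differences of the weights of $R$. Hence, the latter lie in an interval of length $3$. Now Corollary \ref{small} gives $\dim R=1$, a contradiction.
\end{proof}

\section{Holomorphic forms on varieties with everywhere good reduction}\label{forms}

In this section, $X$ is a smooth projective variety over $\IQ$ with everywhere good reduction.

\subsection{Correspondences from a product}

\begin{prop}\label{correspondence}
Let $F$ and $W$ be smooth projective complex varieties. Let $1\le k\le 3$, $m\ge 0$, and $q=k+m$. Suppose that
\[
 \gamma\colon \Ho^k(F)\otimes\Ho^m(W)\to\Ho^q(X)
\]
is induced by an algebraic cycle of codimension $\dim F+\dim W$ on $F\times W\times X_\IC$. Then $\gamma$ vanishes on $\Ho^{k,0}(F)\otimes\Ho^{m,0}(W)$.
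\end{prop}

The proof rests on two lemmas. We may assume that $m\le d:=\dim W$, as otherwise $\Ho^{m,0}(W)=0$.

\begin{lemma}\label{spread}
It suffices to prove Proposition \ref{correspondence} when $F$, $W$ and the cycle are defined over $\Qbar$.
\end{lemma}
\begin{proof}
We can spread out $F$ and $W$ to smooth projective families over a smooth $\Qbar$-variety $B$, and the cycle to a cycle on the fibre product of these families with $X\times B$. The given data form the fibre over a point of $B(\IC)$. The cycle induces a morphism of variations of Hodge structure on the connected manifold $B(\IC)$. Its image is a variation of Hodge structure, so it has constant Hodge numbers. The assertion of the proposition is that the Hodge number $h^{q,0}$ of this image is zero. We may therefore check it at a point of $B(\Qbar)$.
\end{proof}

From now on, $F$, $W$, the cycle, and an ample class $L$ on $W$ are defined over a number field $K$ which is Galois over $\IQ$. By the hard Lefschetz theorem, the pairing
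\[
 Q(x,y)=\int_W x\cup y\cup L^{d-m}
\]
on $\Ho^m(W)$ is non-degenerate. Choose bases $(e_j)$ and $(e_j')$ which are dual with respect to $Q$, and set $e=\sum_je_j\otimes e_j'$. This is a rational tensor of Hodge type $(m,m)$, and $G_K$ acts on it by $\cyc^{-m}$. Write $V=\Ho^q(X)$ and define
\[
 \Phi\colon \Ho^k(F)\otimes\Ho^k(F)\to V\otimes V\,,\qquad
 x\otimes y\mapsto\sum_j\gamma(x\otimes e_j)\otimes\gamma(y\otimes e_j')\,.
\]
Let $T\subset V\otimes V$ be the image of $\Phi$. It is a $\IQ$-vector space, so we can study it both $p$-adically and over $\IC$.

\begin{lemma}\label{sign}
The involution $F_\infty\otimes F_\infty$ acts on $T$ as multiplication by $(-1)^q$.
\end{lemma}
\begin{proof}
Set $U=\Ho^k(F)\otimes\Qpbar$ and $T_p=T\otimes\Qpbar$. As $\gamma$ is $G_K$-equivariant, $T_p$ is $G_K$-stable and a quotient of $U\otimes U\otimes\cyc^{-m}$. Let
\[
 J=\sum_{g\in G_\IQ/G_K}gT_p\ \subset\ (V\otimes V)\otimes\Qpbar\,.
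\]
By \ref{H2}, this is a representation of $G_\IQ$ which is of level one and pure of weight $2q$. Each $gT_p$ is $G_K$-stable, since $G_K$ is normal in $G_\IQ$.

Let $N$ be a constituent of $J$. By Lemma \ref{connected}, the restriction $N|_{G_K}$ is irreducible, so it is a constituent of some $gT_p$. As $N$ is a representation of the whole group $G_\IQ$, the conjugate of $N|_{G_K}$ by $g$ is isomorphic to $N|_{G_K}$. Hence, $N|_{G_K}$ is a constituent of $T_p$. Proposition \ref{square}, applied to $N\otimes\cyc^m$, shows that $N$ is a power of $\cyc$. By purity, $N=\cyc^{-q}$.

Thus, $(-1)^q$ is the only eigenvalue of $c$ on $J$. Since $c^2=1$, it acts on $J$ by this scalar. The assertion now follows from \ref{H3}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{correspondence}]
The Hermitian form $i^{m^2}Q(x,\bar y)$ is positive definite on $\Ho^{m,0}(W)$. Let $w_1,\dots,w_s$ be an orthonormal basis. The tensor $e$ lies in $\bigoplus_{a+b=m}\Ho^{a,b}(W)\otimes\Ho^{b,a}(W)$, and its component with $(a,b)=(m,0)$ is $\lambda\sum_jw_j\otimes\bar w_j$ for a constant $\lambda\neq0$.

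Let $u\in\Ho^{k,0}(F)$ and consider $t=\Phi(u\otimes\bar u)\in T\otimes\IC$. Since $\gamma$ is a morphism of Hodge structures,
\[
 t\in\bigoplus_{a+b=m}\Ho^{k+a,b}(X)\otimes\Ho^{b,k+a}(X)\,.
\]
As $k\ge1$, the component of $t$ in $\Ho^{0,q}(X)\otimes\Ho^{q,0}(X)$ is zero. Its component in $\Ho^{q,0}(X)\otimes\Ho^{0,q}(X)$ is
\begin{equation}\label{positive}
 \lambda\sum_{j=1}^s v_j\otimes\bar v_j\,,\qquad\text{where } v_j=\gamma(u\otimes w_j)\,.
\end{equation}
By \ref{H3}, the involution $F_\infty\otimes F_\infty$ interchanges these two summands. By Lemma \ref{sign}, it maps $t$ to $\pm t$. So \eqref{positive} is zero as well. For every linear form $\varphi$ on $\Ho^{q,0}(X)$, applying $\varphi\otimes\bar\varphi$ gives $\sum_j|\varphi(v_j)|^2=0$. Hence, all the $v_j$ vanish.
\end{proof}

\subsection{Proof of Theorem \ref{ideal}}
The algebra $\Omega(M)$ is a birational invariant of smooth projective varieties. After resolving the indeterminacy, we may thus assume that $f$ is a surjective morphism. Let $L$ be an ample class on $M$, set $r=\dim M-\dim X$, and consider
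\[
 \tau\colon\Ho^*(M)\to\Ho^*(X)\,,\qquad \alpha\mapsto f_*(\alpha\cup L^r)\,.
\]
This map preserves the degree and is induced by an algebraic cycle. By the projection formula, $\tau\circ f^*$ is multiplication by the degree of $L$ on a general fibre of $f$, which is positive.

The cup product is the pull-back along the diagonal $M\to M\times M$. So Proposition \ref{correspondence} applies to $F=W=M$ and $\gamma(u\otimes w)=\tau(u\cup w)$. It shows that $\tau(u\wedge w)=0$ for all holomorphic forms $u$ and $w$ on $M$ with $1\le\deg u\le3$. In other words, $\tau$ vanishes on $\fa(M)$. If $\alpha\in\Omega(X_\IC)$ satisfies $f^*\alpha\in\fa(M)$, then $\tau(f^*\alpha)=0$, and hence $\alpha=0$.\qed

\section{Structure of the Beauville--Bogomolov cover}\label{structure}

\subsection{An example}\label{example}
The following complex version of the Hantzsche--Wendt manifolds shows that the Hodge numbers in \eqref{FA} do not detect an abelian factor.

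Let $n\ge5$ be odd, let $E_1,\dots,E_n$ be complex elliptic curves, and let $t_j\in E_j$ be points of order two. For $1\le i\le n-1$, let $g_i$ be the involution of $A=E_1\times\dots\times E_n$ given by
\[
 z_i\mapsto z_i+t_i\,,\qquad z_{i+1}\mapsto-z_{i+1}+t_{i+1}\,,\qquad z_j\mapsto-z_j\quad\text{for $j\neq i,i+1$.}
\]
These involutions commute. Let $\Sigma\subset\{1,\dots,n-1\}$ be non-empty. The product $\prod_{i\in\Sigma}g_i$ acts by a non-trivial translation on $E_j$, where $j=\min\Sigma$ if $|\Sigma|$ is odd and $j=\max\Sigma+1$ if $|\Sigma|$ is even. Hence, the group $G=\langle g_1,\dots,g_{n-1}\rangle$ acts freely. Its linear parts are exactly the even sign changes.

It follows that $A/G$ has trivial canonical bundle. Its cohomology is spanned by the products of the point classes of the $E_j$ together with $\Ho^1(E_1)\otimes\dots\otimes\Ho^1(E_n)$. In particular, $h^{a,b}(A/G)=0$ whenever $a\neq b$ and $a+b\neq n$.

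\subsection{Trivial canonical bundle}

\begin{proof}[Proof of Theorem \ref{main}]
Let $f\colon X'\to X_\IC$ be a cover as in \eqref{BB}, and let $\alpha$ be a nowhere vanishing form of top degree on $X_\IC$. Then $f^*\alpha$ is the exterior product of volume forms of the factors. By Theorem \ref{ideal}, it does not lie in $\fa(X')$. So no factor $P$ of positive dimension has its volume form in $\fa(P)$.

The volume form of an abelian variety is a product of $1$-forms, that of a hyperk\"ahler manifold is a power of a $2$-form, and that of a Calabi--Yau threefold has degree $3$. Hence, $X'$ is a product of Calabi--Yau manifolds of dimension at least $4$. In particular, $X'$ is simply connected, so the finite cover $f$ is the universal cover.
\end{proof}

\begin{cor}
Let $X$ be as in Theorem \ref{main} with $1\le\dim X\le7$. Then the universal cover of $X_\IC$ is a Calabi--Yau manifold. If, in addition, $\dim X$ is even, then $X_\IC$ is simply connected.
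\end{cor}
\begin{proof}
There is room for only one factor. If its dimension is even, then $\chi(\reg_{X'})=2$. As the volume form descends to $X_\IC$, we also have $\chi(\reg_{X})=2$. Thus, the cover has degree one.
\end{proof}

\subsection{Torsion canonical bundle}\label{torsion}
A cover as in \eqref{BB} exists as soon as the canonical bundle is torsion. Its volume form need not descend, and we use the Euler characteristic instead.

\begin{prop}\label{torsionprop}
Let $X$ be a smooth projective variety over $\IQ$ with everywhere good reduction and torsion canonical bundle, and let $X'$ be as in \eqref{BB}. Assume that no $Z_j$ has odd dimension at least $5$. Then $A$ is a point and every $Z_j$ has even dimension. In particular, $\pi_1(X(\IC))$ is finite.
\end{prop}
\begin{proof}
Let $Z$ be the product of those $Z_j$ whose dimension is at least $4$. By the K\"unneth formula, $\Omega(X')/\fa(X')\cong\Omega(Z)$. So Theorem \ref{ideal} gives an injection of graded algebras $\Omega(X_\IC)\hookrightarrow\Omega(Z)$. By assumption, $\Omega(Z)$ is concentrated in even degrees. It follows that $\chi(\reg_X)>0$, and hence $\chi(\reg_{X'})>0$. This rules out a non-zero abelian factor as well as a Calabi--Yau factor of odd dimension.
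\end{proof}

\begin{cor}
Let $X$ be a smooth projective variety over $\IQ$ with everywhere good reduction and torsion canonical bundle. If $\dim X\le5$, then $\pi_1(X(\IC))$ is finite.
\end{cor}
\begin{proof}
Either Proposition \ref{torsionprop} applies, or $X'$ is a Calabi--Yau fivefold.
\end{proof}

\begin{remark}
Theorem \ref{ideal} says nothing about a variety without holomorphic forms of positive degree, such as an Enriques surface. This is the reason why hyperk\"ahler factors are not excluded in Proposition \ref{torsionprop}.
\end{remark}

\section{Further remarks}\label{further}

Throughout this section, $X$ is a smooth projective variety over $\IQ$ with everywhere good reduction.

\subsection{Varieties dominated by products}
If $M$ is a product of smooth projective varieties of dimension at most $3$, then $\fa(M)$ contains all forms of positive degree. Hence, Corollary \ref{introcor} follows from Theorem \ref{ideal} after resolving the singularities of the factors. For forms of top degree, a condition on a single factor is enough.

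\begin{prop}\label{sweep}
Let $F$ and $W$ be smooth projective complex varieties with $\dim F>0$, and suppose that there is a dominant, generically finite rational map $F\times W\dashrightarrow X_\IC$. Assume one of the following:
\begin{enumerate}
\item $\dim F\le3$,
\item $F$ is an abelian variety,
\item $\Ho^0(F,\omega_F)$ is spanned by a power of a holomorphic $2$-form.
\end{enumerate}
Then $\Ho^0(X,\omega_X)=0$.
\end{prop}
\begin{proof}
In each case, $\Ho^0(\omega_F)\subset\fa(F)$. Thus, $\Ho^0(\omega_{F\times W})=\Ho^0(\omega_F)\otimes\Ho^0(\omega_W)$ is contained in $\fa(F\times W)$, and Theorem \ref{ideal} applies.
\end{proof}

Many Calabi--Yau manifolds of large dimension are dominated by such products. This holds for resolutions of quotients of abelian varieties, for the manifolds that Cynk and Hulek \cite{CH} build from elliptic curves, and, by \cite{SK}, for Fermat hypersurfaces and resolutions of their quotients. By Proposition \ref{sweep}, none of them is birational over $\IC$ to a variety over $\IQ$ with everywhere good reduction.

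\subsection{Varieties of Kodaira dimension zero}
Theorem \ref{ideal} is of a birational nature, so Theorem \ref{main} extends to singular minimal models.

Let $X_0$ be a normal projective complex variety with canonical singularities and trivial canonical divisor. By \cite[Thm.\ 1.5]{HP}, it has a finite quasi-\'etale cover which is a product of an abelian variety, irreducible symplectic varieties and irreducible Calabi--Yau varieties, all with canonical singularities and trivial canonical divisor. According to the preprint \cite[Thm.\ 1.2]{FGSW}, it also has a finite \'etale cover $A\times Y$ with $A$ abelian and $Y$ simply connected. We use the latter result only for the last assertion of the following

\begin{cor}
Suppose that $X_\IC$ is birational to a variety $X_0$ as above. Then every factor of positive dimension in the decomposition of \cite{HP} is an irreducible Calabi--Yau variety of dimension at least $4$. Moreover, $\pi_1(X(\IC))$ is finite.
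\end{cor}
\begin{proof}
Since $X_0$ has canonical singularities, $h^0(\omega_X)=1$. Likewise, a resolution $F$ of a factor has $h^0(\omega_F)=1$. If the factor is symplectic, its symplectic form extends to $F$ by \cite[Thm.\ 1.4]{GKKP}, and the top power of this form spans $\Ho^0(\omega_F)$. So the first assertion follows from Proposition \ref{sweep}. By the same proposition, the abelian factor of the cover $A\times Y$ is a point. Hence, $\pi_1(X_0)$ is finite. This group equals $\pi_1(X(\IC))$, because resolving klt singularities does not change the fundamental group \cite{Tak}.
\end{proof}

Without assuming a minimal model, we still get

\begin{cor}
Suppose that $X$ has Kodaira dimension zero and $\Ho^0(X,\omega_X)\neq0$. Then every connected finite \'etale cover $M$ of $X_\IC$ has $b_1(M)=0$.
\end{cor}
\begin{proof}
The Kodaira dimension of $M$ is zero, so $h^0(\omega_M)=h^0(\omega_M^{2})=1$. Under this condition, the exterior product with any non-zero holomorphic $1$-form is a surjection $\Ho^0(\Omega_M^{\dim M-1})\to\Ho^0(\omega_M)$; see \cite[Prop.\ 2.1 and proof of Prop.\ 2.2]{EL}. If $b_1(M)>0$, we would therefore have $\Ho^0(\omega_M)\subset\fa(M)$, contradicting Theorem \ref{ideal}.
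\end{proof}

\subsection{The bound on the dimension of the factors}
The numbers $3$ and $7$ entered our proofs only through Theorem \ref{Fontaine}. Suppose that its conclusion holds for some odd prime $p$ and Hodge--Tate weights in $[0,w]$, with $w\ge3$. Then the same arguments prove Theorem \ref{ideal} for the ideal generated by the forms of degree $1,\dots,w$. Accordingly, all the factors in Theorem \ref{main} then have dimension greater than $w$.

\end{document}
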